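\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bq}{\boldsymbol{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\bookbox}[1]{\par\medskip\noindent
\framebox[\textwidth]{\begin{minipage}{0.95\textwidth}#1\end{minipage}}\par\medskip}

\title{Optimal rates for prediction under imperfect monitoring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
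\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the optimal rate of convergence of Rustichini's regret in every finite game of prediction under imperfect monitoring. Unless one mixed action is always optimal, the minimax expected per-round regret lies between $c\,n^{-\beta}$ and $C(\ln^2 n/n)^{\beta}$, where $\beta$ is a rational number that depends on the game. We describe the set of possible exponents exactly. Its elements up to $1/2$ are $1/3,3/7,7/15,\ldots$ and $1/2$, the next one is $9/17$, and it contains all rationals in $[3/5,1]$. If the feedback depends only on the outcome, the possible exponents are $1/2,3/4,7/8,\ldots$ and $1$. The upper bounds are achieved by an explicit forecaster and have high-probability versions. An example shows that logarithmic factors cannot be avoided in general.
\end{abstract}

\section{Introduction}

A forecaster who plays repeatedly against an unknown environment, and who observes its moves, can earn asymptotically as much as the best fixed action in hindsight (Hannan~\cite{Han57}, Blackwell~\cite{Bla56}). Under \emph{imperfect monitoring} the forecaster only observes a signal, and this goal may be out of reach. Rustichini~\cite{Rus99} found the goal that can always be reached: the largest reward that could be guaranteed if the average distribution of the signals were known in advance. We study how fast it can be approached.

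Lugosi, Mannor, and Stoltz~\cite{LMS08} gave the first explicit forecasters for the general problem. Up to logarithmic factors, their per-round regret after $n$ rounds is of order $n^{-1/5}$ in general, and of order $n^{-1/4}$ when the signals depend only on the outcome. Perchet~\cite{Per11} improved the general rate to $n^{-1/3}$. Mannor, Perchet, and Stoltz~\cite{MPS14} developed efficient strategies based on approachability, and Kwon and Perchet~\cite{KP17} obtained the rates $n^{-1/3}$ and $n^{-1/2}$ for approachability in the two cases. The rate $n^{-1/3}$ cannot be improved for all games at once, by a lower bound of Cesa-Bianchi, Lugosi, and Stoltz~\cite{CLS06}.

What remains is to find the optimal rate of each game. For the regret against the best fixed action this is well understood: the minimax per-round regret is $0$ or of order $n^{-1/2}$, $n^{-1/3}$, or $1$, up to logarithmic factors (Bart\'ok, Foster, P\'al, Rakhlin, and Szepesv\'ari~\cite{BFPRS14}, Lattimore and Szepesv\'ari~\cite{LS19}). For Rustichini's regret, the closest work is that of Lattimore~\cite{Lat22}. For deterministic signals, he expressed the limit superior of $\ln(\text{regret})/\ln n$ through an information ratio. He also exhibited a game with rate $n^{-3/7}$ up to subpolynomial factors, so the classical list of rates is incomplete. His theorem does not say which exponents occur, and its lower bound holds along a subsequence of horizons.

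We give the complete list of exponents. For each game, with deterministic or random signals, we prove upper and lower bounds that match up to logarithmic factors for all large $n$. We show that the exponent is generated by a recursion based on the operation $(a,b)\mapsto(1+a+b)/2$, and that every solution of this recursion comes from a game. The rates slower than $n^{-1/2}$ turn out to be exactly
\[
n^{-1/3},\quad n^{-3/7},\quad n^{-7/15},\quad \ldots,\quad n^{-(2^k-1)/(2^{k+1}-1)},\quad\ldots
\]
This sequence iterates the mechanism of Lattimore's example, and we believe that he anticipated it. We prove that all these rates occur and that no others do. There are also infinitely many rates faster than $n^{-1/2}$. They are caused by signals of small probability.

Several of our tools come from earlier work. The forecaster uses the exploration-by-optimisation method of Lattimore and Szepesv\'ari~\cite{LS20} and Lattimore and Gy\"orgy~\cite{LG21}. As in~\cite{Lat22}, it runs a logarithmic barrier over the affine pieces of the target function, and the stopping argument in our lower bound is adapted from that paper. Offsetting regret by a Hellinger distance follows Foster et al.~\cite{FKQR21,FRSS22}. To obtain high-probability bounds with a logarithmic barrier we use a variant of the increasing learning rates of Lee, Luo, Wei, and Zhang~\cite{LLWZ20}. The main new ingredients are Proposition~\ref{prop:phi}, which finds the possible orders of growth of the relevant complexity, and the constructions of Sections~\ref{sec:det}--\ref{sec:log}.

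Section~\ref{sec:setup} describes the model and states the results. Section~\ref{sec:phi} introduces a complexity function $\varphi$ and determines its order. Sections~\ref{sec:upper} and~\ref{sec:lower} bound the regret from above and below in terms of $\varphi$. Sections~\ref{sec:det} and~\ref{sec:out} construct games with prescribed exponents. Section~\ref{sec:log} shows that the minimax regret need not be of the exact order of any power of $n$.

\section{Problem setup, notation}\label{sec:setup}

We use the model of~\cite{LMS08}. A game consists of $N$ actions, $M$ outcomes, a finite set $\cS$ of signals, rewards $r(i,j)\in[0,1]$, and distributions $H(i,j)$ on $\cS$. The feedback is \emph{deterministic} if every $H(i,j)$ is a point mass. It \emph{depends only on the outcome} if $H(i,j)$ does not depend on $i$.

\bookbox{
\begin{center}\textsc{The prediction game}\end{center}
In each round $t=1,\ldots,n$:
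\begin{enumerate}
\item the environment selects an outcome $J_t$, possibly at random, knowing all past outcomes, actions, and signals;
\item the forecaster selects a distribution $\bp_t$, as a function of its past actions and signals, and draws $I_t$ from $\bp_t$;
\item the forecaster earns $r(I_t,J_t)$ and observes only a signal $s_t$ drawn from $H(I_t,J_t)$.
\end{enumerate}}

By Kuhn's theorem, further private randomization would not help the forecaster. We extend $r$ and $H$ linearly to distributions $\bp$ over actions and $\bq$ over outcomes. Let $\cF$ be the polytope of all vectors $H(\cdot,\bq)$. An element $\Delta\in\cF$ gives a distribution $\Delta_i$ on $\cS$ for each action $i$. Define
\[
\rho(\bp,\Delta)=\min_{\bq:\,H(\cdot,\bq)=\Delta}r(\bp,\bq),\qquad
\rho^*(\Delta)=\max_{\bp}\rho(\bp,\Delta),\qquad
g(\bp,\Delta)=\rho^*(\Delta)-\rho(\bp,\Delta).
\]
We call $g\in[0,1]$ the \emph{gap}. With $\overline{\bq}_n$ the empirical distribution of $J_1,\ldots,J_n$, the per-round regret and its minimax value are
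\[
R_n=\rho^*\bigl(H(\cdot,\overline{\bq}_n)\bigr)-\frac1n\sum_{t=1}^n r(I_t,J_t),
\qquad
V_n=\inf_{\text{forecaster}}\ \sup_{\text{environment}}\E R_n .
\]
A game is \emph{trivial} if some $\bp$ satisfies $g(\bp,\Delta)=0$ for all $\Delta\in\cF$.

The letters $c$ and $C$ denote positive constants that depend only on the game and may change from line to line. We write $f_1\asymp f_2$ if $cf_2\le f_1\le Cf_2$ for all large values of the argument.

\begin{definition}
A finite set $W\subset[0,\infty)$ is \emph{admissible} if it contains $0$ and at least one other number, and every nonzero $w\in W$ can be written as
\begin{equation}\label{eq:fuse}
w=\frac{1+a+b}{2}\qquad\text{with } a,b\in W .
\end{equation}
Let $\cB$ consist of $1$ and of all numbers $u/(1+u)$, where $u$ is the largest element of an admissible set.
\end{definition}

For each nonzero $w\in W$ we fix a representation~\eqref{eq:fuse} with $a=a(w)\ge b=b(w)$. Then $b(w)\le w-1/2$, so iterating the map $b$ leads from any element of $W$ to $0$.

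The intuition behind~\eqref{eq:fuse} is as follows. Suppose that the forecaster can afford a cumulative regret $\gamma$, and that an observation costs $\gamma^{-a}$ and has variance $\gamma^{-b}$. It can then buy $\gamma^{1+a}$ observations, which give a precision of $\gamma^{-(1+a+b)/2}$. The costs and the variances may in turn be quantities that were too small to be detected by other actions.

\begin{theorem}\label{thm:main}
A trivial game has $V_n=0$. For every other game there is a number $\beta\in\cB$, called its exponent, such that for all large $n$,
\[
c\,n^{-\beta}\le V_n\le C\left(\frac{\ln^2 n}{n}\right)^{\beta}.
\]
Moreover, for all $n\ge2$ and $\delta\in(0,1)$ there is a forecaster such that, against every environment, with probability at least $1-\delta$,
\[
R_n\le C\left(\frac{\ln n\,\ln(n/\delta)}{n}\right)^{\beta}+\sqrt{\frac1{2n}\ln\frac2\delta}\,.
\]
If $\beta<1/2$ and $n$ is large, then for every forecaster some environment forces $\PP(R_n\ge c\,n^{-\beta})\ge c$.
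\end{theorem}

\begin{theorem}\label{thm:all}
The exponents of nontrivial games form the following sets.
\begin{enumerate}
\item[(a)] For general feedback, and already for deterministic feedback, the set is $\cB$.
\item[(b)] For feedback depending only on the outcome, it is $\{1-2^{-k}:k\ge1\}\cup\{1\}$.
\item[(c)] For deterministic feedback depending only on the outcome, it is $\{1/2\}$.
\end{enumerate}
\end{theorem}

Part (c) is essentially the full-information result and is included for completeness. The next proposition, proved in Appendix~\ref{app:B}, describes $\cB$.

\begin{proposition}\label{prop:B}
All elements of $\cB$ are rational. Those smaller than $9/17$ are $1/2$ and the numbers $(2^k-1)/(2^{k+1}-1)$, $k\ge1$. The set $\cB$ contains $9/17$ and every rational in $[3/5,1]$. Whether a given rational in $(9/17,3/5)$ belongs to $\cB$ can be decided by a finite search.
\end{proposition}

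\begin{remark}
The operation~\eqref{eq:fuse}, restricted to $|a-b|<1$, generates the \emph{fusible numbers} studied by Erickson, Nivasch, and Xu~\cite{ENX22}. Thus $u/(1+u)\in\cB$ for every positive fusible number $u$. Admissible sets are more general, because the relations~\eqref{eq:fuse} may be circular.
\end{remark}

\section{Some analytical properties of the gap}\label{sec:phi}

We begin with a polyhedral description of $g$. Decompositions of this kind appear in~\cite{Per11,MPS14,KP17,Lat22}. A proof is given in Appendix~\ref{app:A}.

\begin{lemma}\label{lem:cells}
There are finitely many polytopes, called cells, whose union is $\cF$, and a finite set $\Pi$ of distributions over the actions, such that:
\begin{enumerate}
\item[(i)] $\rho^*=\max_{\pi\in\Pi}\rho(\pi,\cdot)$, and $\rho^*$ is a maximum of finitely many affine functions;
\item[(ii)] for every $\bp$, the function $g(\bp,\cdot)$ is affine on each cell;
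\item[(iii)] every $\bp$ is a convex combination $\sum_{\pi\in\Pi}\mu_\pi\pi$ for which $g(\bp,\cdot)=\sum_{\pi}\mu_\pi\,g(\pi,\cdot)$.
\end{enumerate}
\end{lemma}

Fix affine functions $\ell_1,\ldots,\ell_m$ with $\rho^*=\max_k\ell_k$ on $\cF$. We repeat one if necessary so that $m\ge2$, and we choose $B\ge1$ with $|\ell_k|\le B$ on $\cF$. Let $D(\mu,\nu)=\sum_s\bigl(\sqrt{\mu(s)}-\sqrt{\nu(s)}\bigr)^2$ be the squared Hellinger distance. We often use that, for $y,z\ge0$ and with $0/0=0$,
\begin{equation}\label{eq:hel}
\frac{(y-z)^2}{2(y+z)}\le\bigl(\sqrt y-\sqrt z\bigr)^2\le\frac{(y-z)^2}{y+z}.
\end{equation}
For $\gamma>0$ define
\begin{equation}\label{eq:phi}
\varphi(\gamma)=\max_{\Delta^0,\ldots,\Delta^m\in\cF}\ \min_{\bp}\ \sum_{k=1}^m\Bigl(g(\bp,\Delta^k)-\gamma\sum_{i=1}^N p_i\,D(\Delta^k_i,\Delta^0_i)\Bigr).
\end{equation}
This is an offset form of the information ratio of~\cite{Lat22}. We have $0\le\varphi\le m$, where the lower bound comes from taking all the $\Delta^k$ equal. By Lemma~\ref{lem:cells}(iii), the minimum over $\bp$ is attained on $\Pi$.

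\begin{proposition}\label{prop:phi}
Either $\varphi(\gamma)=0$ for all large $\gamma$, or $\varphi(\gamma)\asymp\gamma^{-u}$, where $u$ is the largest element of an admissible set $W$. If the feedback depends only on the outcome, then $W$ can be chosen so that $a(w)=u$ for all nonzero $w\in W$.
\end{proposition}

The proof uses a standard consequence of the Tarski--Seidenberg theorem and of Puiseux expansions (see~\cite{BCR98}). If a bounded nonnegative function of $\gamma$ is defined by a first-order formula in polynomial inequalities with real coefficients, then it either vanishes for all large $\gamma$ or is $\asymp\gamma^{-w}$ for some $w\ge0$. We call $w$ its \emph{order}, and set $w=\infty$ in the first case. The way orders are halved below is reminiscent of Sturm's error bounds for linear matrix inequalities~\cite{Stu00}.

\begin{proof}
\emph{Step 1: a family of convex programs.}
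Choose a cell for each $k=0,\ldots,m$, and write $\Delta^k=\sum_v\lambda_{k,v}\,v$, where $v$ runs over the vertices of the $k$-th cell. The vector $\lambda=(\lambda_e)_{e\in E}$, with $e=(k,v)$, ranges over a product of simplices $\Lambda$. By Lemma~\ref{lem:cells}(ii),
\[
G_\pi(\lambda):=\sum_{k=1}^m\sum_v\lambda_{k,v}\,g(\pi,v)=\sum_{k=1}^m g(\pi,\Delta^k).
\]
Let $A_0=\min_{\pi\in\Pi}G_\pi$. For each triple $l=(k,i,s)$ with $k\ge1$, let
\[
A_l=\min_{\pi\in\Pi:\,\pi_i>0}G_\pi,\qquad
Y_l=\Delta^k_i(s)+\Delta^0_i(s)+A_0,\qquad
d_l=\Delta^k_i(s)-\Delta^0_i(s).
\]
If the feedback depends only on the outcome, we set $A_l=A_0$ instead. Each $d_l$ is linear in $\lambda$. The functions $A_0,A_l,Y_l$ are built from the coordinates $\lambda_e$ by nonnegative linear combinations and minima. They are therefore concave, nondecreasing, and positively homogeneous on $[0,\infty)^E$. The set
\[
\Lambda_\gamma=\bigl\{\lambda\in\Lambda:\ \sqrt\gamma\,|d_l(\lambda)|\le\sqrt{A_l(\lambda)Y_l(\lambda)}\ \text{ for all }l\bigr\}
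\]
is compact and convex, and it shrinks as $\gamma$ grows. Let $\chi(\gamma)$ be the maximum of $A_0$ over $\Lambda_\gamma$ and over all choices of cells. We claim that for some constants $c_1,c_2>0$,
\begin{equation}\label{eq:chi}
\varphi(\gamma)\le\chi(c_1\gamma),\qquad \chi(\gamma)\le4\,\varphi(c_2\gamma).
\end{equation}

For the first inequality, let $\lambda$ represent a maximizer in~\eqref{eq:phi}. Every $\pi\in\Pi$ satisfies
\[
G_\pi\ge\varphi(\gamma)+\gamma\sum_{k,i}\pi_i\,D(\Delta^k_i,\Delta^0_i).
\]
Hence $A_0\ge\varphi(\gamma)$. Also, by~\eqref{eq:hel}, $A_lY_l\ge c_1\gamma\,d_l^2$, where $2c_1$ is the smallest positive coordinate of an element of $\Pi$. The latter remains true with $A_l=A_0$ if $D(\Delta^k_i,\Delta^0_i)$ does not depend on $i$.

For the second inequality, take $\lambda\in\Lambda_\gamma$ with $\eps=A_0(\lambda)>0$. Let $\Delta^\circ$ be the average of the $H(\cdot,j)$, and put
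\[
\widetilde\Delta^k=(1-\theta)\Delta^k+\theta\Delta^\circ,\qquad \theta=\frac{\eps}{2m(2B+1)}\le\frac16 .
\]
This shift lowers $\rho^*$ by at most $2B\theta$. It raises the convex function $\rho(\pi,\cdot)$ by at most $\theta$. Thus $\sum_{k\ge1} g(\pi,\widetilde\Delta^k)\ge G_\pi-\eps/2\ge G_\pi/2$. If $\Delta^\circ_i(s)=0$, then every element of $\cF$ vanishes at $(i,s)$. Otherwise $\widetilde\Delta^k_i(s)+\widetilde\Delta^0_i(s)\ge cY_l$, and~\eqref{eq:hel} bounds the contribution of $s$ to $D(\widetilde\Delta^k_i,\widetilde\Delta^0_i)$ by $Cd_l^2/Y_l\le CA_l/\gamma$. Since $A_l\le G_\pi$ whenever $\pi_i>0$,
\[
\gamma\sum_{k,i}\pi_i\,D(\widetilde\Delta^k_i,\widetilde\Delta^0_i)\le CG_\pi .
\]
With $c_2=1/(4C)$, the sum in the definition of $\varphi(c_2\gamma)$ is at least $G_\pi/4\ge\eps/4$ for every $\pi\in\Pi$. This proves~\eqref{eq:chi}.

There are finitely many choices of cells. It therefore suffices to fix one for which $\Lambda_\gamma$ is never empty, and to show that the order $u$ of $\max_{\Lambda_\gamma}A_0$ is infinite or as described in the proposition. By compactness, some point of $\Lambda$ then has $d_l=0$ for all $l$.

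\emph{Step 2: one point nearly maximizes all coordinates.}
Let $z_e(\gamma)=\max_{\Lambda_\gamma}\lambda_e$, and let $w_e$ be its order. Averaging the $|E|$ maximizers gives a point $\lambda^\gamma\in\Lambda_\gamma$ with $\lambda^\gamma\ge z(\gamma)/|E|$ coordinatewise. Hence, for each $A\in\{A_0,A_l,Y_l\}$,
\[
\frac{A(z(\gamma))}{|E|}\le A(\lambda^\gamma)\le\max_{\Lambda_\gamma}A\le A(z(\gamma)).
\]
By the way $A$ is built, the order $w(A)$ of $A(z(\gamma))$ is infinite or equal to one of the $w_e$. Assume that $u=w(A_0)$ is finite. Since $A_l\ge A_0$ and $Y_l\ge A_0$, both $w(A_l)$ and $w(Y_l)$ belong to
\[
W=\{0\}\cup\{w_e:\ w_e\le u\},
\]
and $u=\max W$. Moreover $u>0$. Indeed, at a limit point of the $\lambda^\gamma$ all the $\Delta^k$ coincide, so $A_0$ vanishes there by Lemma~\ref{lem:cells}(i).

\emph{Step 3: linearization.}
Put $\delta_l(\gamma)=\sqrt{A_l(z(\gamma))\,Y_l(z(\gamma))/\gamma}$. Its order is $\bigl(1+w(A_l)+w(Y_l)\bigr)/2$. For a vector $\delta\ge0$, consider the linear program
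\[
Z_e(\delta)=\max\bigl\{\lambda_e:\ \lambda\in\Lambda,\ |d_l(\lambda)|\le\delta_l\ \text{ for all }l\bigr\}.
\]
All points of $\Lambda_\gamma$ are feasible for $\delta=\delta(\gamma)$. Conversely, let $\lambda$ be feasible for $\delta(\gamma)$, and let $\lambda'=(\lambda+\lambda^\gamma)/2$. Then $|d_l(\lambda')|\le\delta_l(\gamma)$ and $\lambda'\ge z(\gamma)/(2|E|)$, so $\lambda'\in\Lambda_{\gamma/(4|E|^2)}$. Therefore
\[
z_e(\gamma)\le Z_e(\delta(\gamma))\le2\,z_e\bigl(\gamma/(4|E|^2)\bigr),
\]
and $Z_e(\delta(\gamma))$ has order $w_e$.

By linear programming duality, $Z_e(\delta)$ is the minimum of finitely many fixed affine functions $y_0+\sum_l y_l\delta_l$ with all $y_l\ge0$. Each of them has $y_0\ge Z_e(0)\ge0$. Consequently $w_e$ equals $0$, $\infty$, or the order of some $\delta_l(\gamma)$. Every nonzero element of $W$ is thus of the form $\bigl(1+w(A_l)+w(Y_l)\bigr)/2$, and $W$ is admissible. If the feedback depends only on the outcome, then $w(A_l)=u$ for all $l$.
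\end{proof}

\section{A forecaster for general feedback signals}\label{sec:upper}

Let $e_k(\bp,j)=\ell_k(H(\cdot,j))-r(\bp,j)\in[-2B,1]$ be the regret with respect to the $k$-th affine piece of $\rho^*$. Then
\begin{equation}\label{eq:dec}
nR_n=\max_{k\le m}\sum_{t=1}^n e_k(\bp_t,J_t)+\sum_{t=1}^n\bigl(r(\bp_t,J_t)-r(I_t,J_t)\bigr).
\end{equation}
The forecaster keeps a number $x_k$ for each piece. A large $x_k$ indicates that it is well ahead of that piece. The following lemma supplies both a mixed action and a way to update the $x_k$. Here $\|\cdot\|$ is the Euclidean norm.

\begin{lemma}\label{lem:step}
Let $\gamma>0$, and let $x\in(0,\infty)^m$ satisfy $\sum_k1/x_k=1$. There are a distribution $\bp$ and vectors $\psi(i,s)\in\R^m$, with $\sum_k\psi_k(i,s)=0$ and $\|\psi(i,s)\|\le1/2$, such that for all $k$ and $j$,
\begin{equation}\label{eq:step}
e_k(\bp,j)-48m\gamma\sum_{i,s}p_i\,H(i,j)(s)\Bigl(x_k\bigl(\psi_k(i,s)-\psi_k(i,s)^2\bigr)-2\|\psi(i,s)\|^2\Bigr)\le\varphi(\gamma).
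\end{equation}
\end{lemma}

\begin{proof}
Use the variables $\bp$ and $\Psi(i,s)=p_i\psi(i,s)$. They range over a compact convex set. On this set the left side of~\eqref{eq:step} is continuous and convex, since its quadratic terms are nonnegative multiples of $\Psi_l(i,s)^2/p_i$. By the minimax theorem, it suffices to fix a distribution $\mu$ on the pairs $(k,j)$ and to satisfy~\eqref{eq:step} on average under $\mu$.

Let $\mu_k$ be the marginal of $k$. Let $\bq^k$ be the conditional law of $j$ given $k$, chosen arbitrarily if $\mu_k=0$. Put $\Delta^k=H(\cdot,\bq^k)$ and $\Delta^0=\sum_k\mu_k\Delta^k$. The average of $e_k(\bp,j)$ is at most $\sum_k\mu_k\,g(\bp,\Delta^k)\le\sum_kg(\bp,\Delta^k)$.

Fix $(i,s)$, and write $\alpha_k=x_k\mu_k\Delta^k_i(s)$ and $\alpha_0=\Delta^0_i(s)$. In the average of the sum in~\eqref{eq:step}, the pair $(i,s)$ contributes $p_iQ(i,s)$, where
\[
Q(i,s)=\sum_{k=1}^m\alpha_k(\psi_k-\psi_k^2)-2\alpha_0\|\psi\|^2 .
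\]
Let $\alpha^+$ and $\alpha^-$ be the largest and smallest of $\alpha_1,\ldots,\alpha_m$. Since $\alpha_0=\sum_k\alpha_k/x_k$, we have $\alpha^-\le\alpha_0\le\alpha^+$. If $\alpha^+=\alpha^-$, take $\psi=0$. Otherwise, let $\psi$ equal $h=(\alpha^+-\alpha^-)/(12\alpha^+)$ at a maximizing index, $-h$ at a minimizing index, and $0$ elsewhere. Then
\[
Q(i,s)\ge(\alpha^+-\alpha^-)h-6\alpha^+h^2=\frac{(\alpha^+-\alpha^-)^2}{24\alpha^+}\ge\frac1{24m}\sum_{k=1}^m\bigl(\sqrt{\alpha_k}-\sqrt{\alpha_0}\bigr)^2 .
\]
The resulting bound also holds when $\alpha^+=\alpha^-$. With $\nu=x_k\mu_k$ and $\omega=1-D(\Delta^k_i,\Delta^0_i)/2\in[0,1]$, summing over $s$ gives
\[
\sum_s\bigl(\sqrt{\alpha_k}-\sqrt{\alpha_0}\bigr)^2=\nu+1-2\omega\sqrt\nu\ge1-\omega^2\ge\tfrac12D(\Delta^k_i,\Delta^0_i).
\]
Thus $48m\sum_sQ(i,s)\ge\sum_kD(\Delta^k_i,\Delta^0_i)$. The average of the left side of~\eqref{eq:step} is therefore at most the sum in~\eqref{eq:phi}, and we let $\bp$ minimize that sum.
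\end{proof}

A pair $(\bp,\psi)$ as in the lemma is found by minimizing the maximum over $(k,j)$ of the left side of~\eqref{eq:step}. This is a convex program whose size does not depend on $n$, although $m$ may be large. The forecaster is given in Figure~\ref{fig:alg}.

\begin{figure}[ht]
\bookbox{
\textbf{Parameters:} $\gamma\ge1$, $L\ge1$.\\
\textbf{Initialization:} $x_{k,1}=X_{k,1}=m$ for $k=1,\ldots,m$.

\smallskip
In each round $t=1,\ldots,n$:
\begin{enumerate}
\item compute $(\bp_t,\psi)$ from Lemma~\ref{lem:step} with $x=x_t$;
\item draw $I_t$ from $\bp_t$, observe $s_t$, and set $\psi_t=\psi(I_t,s_t)$;
\item find $\theta_t\in\R$ and $x_{t+1}\in(0,\infty)^m$ such that $\sum_k1/x_{k,t+1}=1$ and, with $X_{k,t+1}=\max\{X_{k,t},x_{k,t+1}\}$,
\begin{equation}\label{eq:update}
x_{k,t+1}+3L\,(X_{k,t+1}-X_{k,t})=x_{k,t}(1-\psi_{k,t})+\theta_t\qquad\text{for all }k.
\end{equation}
\end{enumerate}}
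\caption{The forecaster for general feedback signals.}\label{fig:alg}
\end{figure}

Step 3 has a unique solution. The left side of~\eqref{eq:update} is an increasing bijection of $(0,\infty)$ as a function of $x_{k,t+1}$. Hence $\sum_k1/x_{k,t+1}$ decreases continuously from $\infty$ to $0$ as $\theta_t$ increases.

\begin{theorem}\label{thm:upper}
Let $n\ge2$, $\gamma\ge1$, $\delta\in(0,1)$, and $L=\ln(2(mn+1)/\delta)$. Against every environment, the forecaster of Figure~\ref{fig:alg} satisfies, with probability at least $1-\delta$,
\[
R_n\le\varphi(\gamma)+C\gamma\,\frac{\ln n\,\ln(n/\delta)}{n}+\sqrt{\frac1{2n}\ln\frac2\delta}\,.
\]
With $\delta=1/n$ it also satisfies $\E R_n\le\varphi(\gamma)+C\gamma(\ln n)^2/n$.
\end{theorem}

\begin{proof}
We show that with probability at least $1-\delta/2$,
\begin{equation}\label{eq:goal}
\max_k\sum_{t=1}^ne_k(\bp_t,J_t)\le n\varphi(\gamma)+C\gamma L\ln n .
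\end{equation}
Both claims then follow from~\eqref{eq:dec}. Indeed, the last sum in~\eqref{eq:dec} has mean zero and obeys the Hoeffding--Azuma inequality, and the left side of~\eqref{eq:goal} never exceeds $n$. For the latter reason we may also assume that $L\le n$.

We start with two deterministic facts. In each round some $k$ has $x_{k,t+1}\le m\le X_{k,t}$, and~\eqref{eq:update} for this $k$ gives $\theta_t\le m$. Hence $x_{l,t+1}\le\frac32x_{l,t}+m\le3X_{l,t}$ for all $l$, and
\begin{equation}\label{eq:growth}
X_{l,t}\le m\,3^{t-1}.
\end{equation}
Next, divide~\eqref{eq:update} by $x_{k,t+1}$ and sum over $k$. Since $x_{k,t+1}=X_{k,t+1}$ whenever $X_{k,t+1}>X_{k,t}$, this gives
\[
\theta_t=\sum_k\left(1-\frac{x_{k,t}(1-\psi_{k,t})}{x_{k,t+1}}\right)+3L\sum_k\left(1-\frac{X_{k,t}}{X_{k,t+1}}\right).
\]
We use $1-y\le-\ln y$, the bound $-\ln(1-y)\le y+y^2$ for $|y|\le1/2$, and $\sum_k\psi_{k,t}=0$. Writing $v_t=\|\psi_t\|^2$ and $Y=\max_kX_{k,n+1}/m$, we obtain by telescoping, for every $\tau\le n$,
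\begin{equation}\label{eq:theta}
\sum_{t\le\tau}\theta_t\le(1+3L)\,m\ln Y+\sum_{t\le\tau}v_t .
\end{equation}

Let $\E_t$ denote conditional expectation given the past and $J_t$. For $k\le m$ and $b\in\{0,\ldots,n-1\}$, let $\xi_t=x_{k,t}/(m3^b)$ if this ratio is at most $1$, and $\xi_t=0$ otherwise. We have $e^{-y}\le1-y+y^2$ for $|y|\le1$, and $e^y\le1+2y$ for $y\in[0,1]$. Therefore the $mn+1$ processes
\[
\exp\sum_{t\le\tau}\xi_t\Bigl(\E_t\bigl[\psi_{k,t}-\psi_{k,t}^2\bigr]-\psi_{k,t}\Bigr)
\qquad\text{and}\qquad
\exp\sum_{t\le\tau}\bigl(v_t-2\E_tv_t\bigr)
\]
are supermartingales. By Ville's maximal inequality, with probability at least $1-\delta/2$ none of them ever exceeds $e^L$. We work on this event.

Given $k$ and $\tau$, we can choose $b$ with $X_{k,\tau}\le m3^b\le3X_{k,\tau}$, by~\eqref{eq:growth}. Summing~\eqref{eq:step} over the rounds then yields
\[
\sum_{t\le\tau}e_k(\bp_t,J_t)\le n\varphi(\gamma)+48m\gamma\Bigl(\sum_{t\le\tau}x_{k,t}\psi_{k,t}+3LX_{k,\tau}-\sum_{t\le\tau}v_t+L\Bigr).
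\]
Summing~\eqref{eq:update} gives
\[
\sum_{t\le\tau}x_{k,t}\psi_{k,t}+3LX_{k,\tau+1}=\sum_{t\le\tau}\theta_t+(1+3L)m-x_{k,\tau+1}.
\]
Together with~\eqref{eq:theta}, these imply
\begin{equation}\label{eq:almost}
\sum_{t\le\tau}e_k(\bp_t,J_t)\le n\varphi(\gamma)+48m\gamma\bigl(5mL(1+\ln Y)-x_{k,\tau+1}\bigr).
\end{equation}
It remains to bound $Y$. The left side of~\eqref{eq:almost} is at least $-2Bn$, while $\varphi\le m$ and $\gamma\ge1$. Hence $x_{k,\tau+1}\le Bn+5mL(1+\ln Y)$ for all $k$ and $\tau$, and
\[
Y\le Bn+5L(1+\ln Y)\le Bn+10L\sqrt Y .
\]
Thus $\sqrt Y\le\sqrt{Bn}+10L\le Cn$, and~\eqref{eq:almost} with $\tau=n$ gives~\eqref{eq:goal}.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

Fix a forecaster. For $\Delta\in\cF$, consider the environment that computes $\bp_t$ and draws $J_t$ from a distribution $\bq_t$ with $H(\cdot,\bq_t)=\Delta$ and $r(\bp_t,\bq_t)=\rho(\bp_t,\Delta)$. Denote the resulting law by $\PP_\Delta$. Given the past, the pair $(I_t,s_t)$ equals $(i,s)$ with probability $p_{i,t}\Delta_i(s)$.

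Choose $\ell\in\{\ell_1,\ldots,\ell_m\}$ with $\ell(\Delta)=\rho^*(\Delta)$. Then $nR_n\ge\sum_t\bigl(\ell(H(\cdot,J_t))-r(I_t,J_t)\bigr)$, and the $t$-th term has conditional mean $g(\bp_t,\Delta)$ given the past. Thus
\begin{equation}\label{eq:env}
nR_n\ge\sum_{t=1}^ng(\bp_t,\Delta)+M_n,
\end{equation}
where $M_n$ is a martingale with mean zero and bounded increments.

\begin{theorem}\label{thm:lower}
For all $n\ge1$, all $\gamma>0$, and every forecaster, there is a $\Delta\in\cF$ such that
\[
\PP_\Delta\left(\sum_{t=1}^ng(\bp_t,\Delta)\ge\frac1m\min\Bigl\{n\varphi(\gamma),\frac{\gamma}{4m^2}\Bigr\}\right)\ge\frac1{2m}.
\]
In particular, $V_n\ge c\min\{\varphi(\gamma),\gamma/n\}$.
\end{theorem}

\begin{proof}
Let $\Delta^0,\ldots,\Delta^m$ attain the maximum in~\eqref{eq:phi}. Put $\eta=1/(4m^2)$ and $\iota_t=\sum_{k,i}p_{i,t}D(\Delta^k_i,\Delta^0_i)$. Let $\tau$ be the first round $t$ with $\iota_1+\cdots+\iota_t>\eta$, or $\tau=n$ if there is none. Along every sequence of observations,
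\[
\sum_{k=1}^m\sum_{t\le\tau}g(\bp_t,\Delta^k)\ge\tau\varphi(\gamma)+\gamma\sum_{t\le\tau}\iota_t\ge\Gamma:=\min\{n\varphi(\gamma),\gamma\eta\}.
\]
Hence, for some $k\ge1$, the event $A=\{\sum_{t\le\tau}g(\bp_t,\Delta^k)\ge\Gamma/m\}$ has probability at least $1/m$ under $\PP_{\Delta^0}$.

Let $P$ be the law of the observations $(I_t,s_t)_{t\le n}$ under $\PP_{\Delta^0}$. Let $Q$ be their law when the signals follow $\Delta^k$ in rounds $t<\tau$ and $\Delta^0$ afterwards. This is well defined, because whether $t<\tau$ is known before round $t$ is played. The event $A$ depends only on the observations before round $\tau$, so $Q(A)=\PP_{\Delta^k}(A)$.

Let $D_t$ be the squared Hellinger distance between the conditional laws of the $t$-th observation under $P$ and $Q$. Then $D_t\le\iota_t$ for $t<\tau$, and $D_t=0$ otherwise. Summing out the observations from the last to the first gives
\[
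1-\tfrac12D(P,Q)=\sum\sqrt{PQ}\ \ge\ \min\prod_{t}\bigl(1-\tfrac12D_t\bigr)\ \ge\ 1-\tfrac12\eta,
\]
where the minimum is over all sequences of observations. Therefore $|P(A)-Q(A)|\le\sqrt{D(P,Q)}\le1/(2m)$, which proves the first claim. The second follows from~\eqref{eq:env}, because $g\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:env}, $V_n\ge0$. In a trivial game, let $\bp$ have zero gap everywhere. Then $\rho^*(H(\cdot,\overline{\bq}_n))\le r(\bp,\overline{\bq}_n)$, so playing $\bp$ in every round gives $\E R_n\le0$.

Now let the game be nontrivial, and apply Proposition~\ref{prop:phi}. Suppose first that $\varphi(\gamma)\asymp\gamma^{-u}$, and put $\beta=u/(1+u)$. The upper bounds follow from Theorem~\ref{thm:upper} with
\[
\gamma=\left(\frac{n}{\ln n\,\ln(n/\delta)}\right)^{1/(1+u)}.
\]
(If this number is less than $1$, they follow from $R_n\le1$.) The lower bound on $V_n$ follows from Theorem~\ref{thm:lower} with $\gamma=n^{1/(1+u)}$. In~\eqref{eq:env} we have $|M_n|\le C\sqrt n$ with probability at least $1-1/(4m)$. If $\beta<1/2$, this is negligible compared with $n^{1-\beta}$, which gives the lower bound in probability.

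Suppose next that $\varphi$ vanishes for large $\gamma$, and put $\beta=1$. The upper bounds follow from Theorem~\ref{thm:upper} with a large constant $\gamma$. By compactness and nontriviality, $\min_{\bp}\max_\Delta g(\bp,\Delta)>0$. The first term of the sum in~\eqref{eq:env} then gives $V_n\ge c/n$.
\end{proof}

\section{Deterministic feedback signals with a prescribed exponent}\label{sec:det}

Our examples all come from the following construction, which allows us to prescribe the gap of each action.

\begin{lemma}\label{lem:build}
Let $K$ be the convex hull of a finite set $Z\subset\R^d$. Let $f_1,\ldots,f_N$ be nonnegative convex functions on $K$ with $\min_if_i=0$ everywhere. Let $h_1,\ldots,h_N$ be affine maps from $K$ to the distributions on $\cS$, such that $h=(h_1,\ldots,h_N)$ is one-to-one. Assume that every $\xi\in K$ is the mean of a distribution on $Z$ under which each $f_i$ has mean $f_i(\xi)$.

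Consider the game with outcomes $j\in Z$, feedback $H(i,j)=h_i(j)$, and rewards $r(i,j)=\kappa\sum_{l\ne i}f_l(j)$, where $\kappa>0$ is so small that $r\le1$. Then $g(\bp,h(\xi))=\kappa\sum_ip_if_i(\xi)$, and hence
\begin{equation}\label{eq:philin}
\varphi(\gamma)=\max_{\xi^0,\ldots,\xi^m\in K}\ \min_i\ \sum_{k=1}^m\Bigl(\kappa f_i(\xi^k)-\gamma D\bigl(h_i(\xi^k),h_i(\xi^0)\bigr)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $H(\cdot,\bq)=h(\xi)$ if and only if $\bq$ has mean $\xi$. For such $\bq$, Jensen's inequality gives $r(\bp,\bq)\ge\kappa\sum_l(1-p_l)f_l(\xi)$, and by assumption equality is attained. So the right side equals $\rho(\bp,h(\xi))$. Its maximum over $\bp$ is $\kappa\sum_lf_l(\xi)$.
\end{proof}

We call $f_i$ the \emph{cost} of action $i$, and we call the action \emph{blind} if its signal is constant. If $K$ is a unit cube and $Z$ is its vertex set, a \emph{probe} of a coordinate is an action that reveals that bit of the outcome. Blind actions and probes give deterministic feedback.

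\begin{proof}[Proof of Theorem~\ref{thm:all}(a)]
By Theorem~\ref{thm:main} we only need to realize each element of $\cB$. Let $W$ be admissible, with largest element $u$. Let $K$ be the unit cube with two coordinates $y_w,z_w$ for each nonzero $w\in W$, and let $Z$ be its vertex set. Put $(y_0,z_0)=(1,0)$ and $x_w=y_w-z_w$. For each nonzero $w$ there are five actions:
\begin{itemize}
\item three blind actions, with costs $(x_w)^+$, $(-x_w)^+$, and $(x_{b(w)}-y_w)^+$;
\item a probe of $y_w$ and a probe of $z_w$, both with cost $|x_{a(w)}|$.
\end{itemize}

Only the assumption on means in Lemma~\ref{lem:build} needs checking. Given $\xi\in K$, define points of the circle $\R/\mathbb Z$ by $o_0=0$ and $o_w=o_{b(w)}+z_{b(w)}$. Let $Y_w$ and $Z_w$ be the arcs that start at $o_w$ and have lengths $y_w$ and $z_w$. Draw a uniform point of the circle, and let the outcome record which arcs contain it. This outcome has mean $\xi$. The arcs $Y_w$ and $Z_w$ are nested, so $(\pm x_w)^+$ and $|x_w|$ have the required means. Finally, $Y_{b(w)}\setminus Z_{b(w)}$ is an arc of length $(x_{b(w)})^+$ that starts at $o_w$. Its part outside $Y_w$ therefore has length $(x_{b(w)}-y_w)^+$, as required.

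We show that $\varphi(\gamma)\asymp\gamma^{-u}$, so that the exponent is $u/(1+u)$. Below, $a$ and $b$ stand for $a(w)$ and $b(w)$.

\emph{Lower bound.} For $\gamma\ge4$ we have $\gamma^{-w}\le\gamma^{-b}/2$. Define $\xi^\pm\in K$ by
\[
y_w=\tfrac12\bigl(\gamma^{-b}\pm\gamma^{-w}\bigr),\qquad z_w=\tfrac12\bigl(\gamma^{-b}\mp\gamma^{-w}\bigr).
\]
Take $\xi^0=\xi^1=\xi^+$ and $\xi^k=\xi^-$ for $k\ge2$. Each blind action costs at least $\gamma^{-u}/4$ at one of the two points. A probe attached to $w$ costs $\gamma^{-a}\ge\gamma^{-u}$ at both. By~\eqref{eq:hel}, the squared Hellinger distance between its two signal distributions is at most $2\gamma^{b-2w}=2\gamma^{-1-a}$. Thus~\eqref{eq:philin} gives $\varphi(\kappa\gamma/(4m))\ge\kappa\gamma^{-u}/4$.

\emph{Upper bound.} Suppose that $\varphi(\gamma)>0$, and take a maximizer in~\eqref{eq:philin}. The sum in~\eqref{eq:philin} is then positive for every action. Let $\zeta_w=\max_{k\ge1}|x_w^k|$, so that $\zeta_0=1$ and $\varphi(\gamma)\le\kappa m\zeta_u$.

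Fix $w\ne0$, and let $k$ range over $1,\ldots,m$. The probes show that the numbers $\sqrt{y^k_w}$ lie in an interval of length $\eta=C\sqrt{\zeta_a/\gamma}$, and likewise for the numbers $\sqrt{z^k_w}$. The blind actions show that $x_w^k$ takes both signs, and that $y^k_w\le\zeta_b$ for some $k$. In particular $z_w^k<y_w^k$ for some $k$. Hence all these square roots are at most $\sqrt{\zeta_b}+2\eta$. It follows that $y^k_w$ and $z^k_w$ each vary by at most $2\eta(\sqrt{\zeta_b}+2\eta)$. As $x^k_w$ takes both signs,
\[
\zeta_w\le C\left(\sqrt{\zeta_a\zeta_b/\gamma}+\zeta_a/\gamma\right).
\]
Put $\Omega=\max_{w\in W}\gamma^w\zeta_w$ and $\omega_w=\gamma^w\zeta_w/\Omega\le1$. Since $w=(1+a+b)/2$ and $w-a-1\le-1/2$, we get
\[
\omega_w\le C\bigl(\sqrt{\omega_{b(w)}}+\gamma^{-1/2}\bigr).
\]
So for any fixed $c'>0$ and all large $\gamma$, the inequality $\omega_w\ge c'$ implies $\omega_{b(w)}\ge(c'/2C)^2$. Start from an element with $\omega_w=1$ and iterate $b$. We reach $0$ in at most $|W|$ steps, so $1/\Omega=\omega_0\ge c$. Hence $\varphi(\gamma)\le C\gamma^{-u}$.

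\emph{The exponent $1$.} Let $K=[0,1]^3$, and let $\Sigma$ be the sum of the coordinates. Use two blind actions with costs $(\Sigma-2)^+$ and $(1-\Sigma)^+$, and three probes with cost $1$. Placing three arcs end to end on the circle gives an outcome whose coordinate sum is $\lfloor\Sigma\rfloor$ or $\lceil\Sigma\rceil$, so Lemma~\ref{lem:build} applies. No $\bp$ has zero gap at both $(0,0,0)$ and $(1,1,1)$, so the game is nontrivial. If $\varphi(\gamma)>0$, a maximizer in~\eqref{eq:philin} contains a point with $\Sigma>2$ and a point with $\Sigma<1$. One of them differs from $\xi^0$ by at least $1/6$ in some coordinate. For the probe of that coordinate, the sum in~\eqref{eq:philin} is at most $\kappa m-c\gamma$. Thus $\varphi(\gamma)=0$ for large $\gamma$.
\end{proof}

\begin{remark}
In these games $\rho(\bp,\cdot)$ is in general not affine, although the feedback is deterministic. The linearity lemma in Section~7 of the arXiv version of~\cite{LMS08} therefore does not hold as stated. The rate $n^{-1/3}$ derived from it there is nevertheless valid, by~\cite{Per11,KP17}.
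\end{remark}

\section{Feedback signals depending only on the outcome}\label{sec:out}

\begin{proof}[Proof of Theorem~\ref{thm:all}(b)]
Suppose that $\beta<1$. By Proposition~\ref{prop:phi} we may take $a(w)=u$ for all nonzero $w\in W$. Then~\eqref{eq:fuse} reads
\[
1+u-b(w)=2\,(1+u-w).
\]
Iterating $b$ from $u$ down to $0$ gives $1+u=2^k$ for some $k\ge1$, that is, $\beta=1-2^{-k}$.

Conversely, let $W=\{w_0,\ldots,w_k\}$ with $w_l=2^k-2^{k-l}$. This set is admissible, with $u=2^k-1$, $a(w_l)=u$, and $b(w_l)=w_{l-1}$. Take the game of Section~\ref{sec:det} for $W$, with the same actions and costs, but change the feedback. Whatever the action, one of the $2k$ coordinates is chosen uniformly at random, and its name and its bit are revealed. The squared Hellinger distance between two signal distributions is now the average of the distances for the individual coordinates.

In the lower bound on $\varphi$, this average is at most $2\gamma^{-1-u}$, and every action costs at least $\gamma^{-u}/4$ at $\xi^+$ or $\xi^-$. In the upper bound, the average is at least $1/(2k)$ times each individual distance, and an action with cost $(x_u)^+$ bounds it by $C\zeta_u/\gamma$. Both arguments therefore go through with other constants, and $\varphi(\gamma)\asymp\gamma^{-u}$. The same change of feedback applies to the game with exponent $1$.
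\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}(c)]
Here $\rho(\bp,\Delta)=\sum_s\Delta(s)\min_jr(\bp,j)$, where the minimum is over the outcomes with signal $s$. This is affine in $\Delta$. If $\rho^*$ were affine too, a $\bp$ with zero gap at a relative interior point of $\cF$ would have zero gap everywhere. So in a nontrivial game there are a relative interior point $\Delta^0$ and a direction $v$ such that, for small $t>0$, the points $\Delta^\pm=\Delta^0\pm tv$ satisfy
\[
g(\bp,\Delta^+)+g(\bp,\Delta^-)\ge\rho^*(\Delta^+)+\rho^*(\Delta^-)-2\rho^*(\Delta^0)\ge ct\qquad\text{for all }\bp .
\]
Also $D(\Delta^\pm,\Delta^0)\le Ct^2$ by~\eqref{eq:hel}. Taking $t$ to be a small multiple of $1/\gamma$ gives $\varphi(\gamma)\ge c/\gamma$, so $\beta\le1/2$. By part (b), $\beta=1/2$. Matching pennies with full information is a nontrivial game of this kind.
\end{proof}

\section{Logarithmic factors}\label{sec:log}

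One may ask whether Theorem~\ref{thm:main} can be sharpened to $V_n\asymp n^{-\beta}$. It cannot. In the game below, one action is free in the hard cases but very costly in a nearby case, and the forecaster has to exclude that case with high confidence before using the action.

\begin{theorem}\label{thm:log}
There is a game such that for all large $n$,
\[
c\,n^{-3/7}(\ln n)^{1/7}\le V_n\le C\,n^{-3/7}(\ln n)^{6/7}.
\]
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem:build} on $K=\{(x,y,z):|x|\le1,\ 0\le y\le1,\ |z|\le1\}$. Actions $1$ to $4$ are blind, with costs
\[
f_1=x^+,\qquad f_2=(-x)^+,\qquad f_3=(z-y)^+,\qquad f_4=(-z)^+ .
\]
Action $5$ has cost $1$. It selects $y$ or $z$ by a fair coin, and reports its choice and a bit with mean $(2+y)/4$ or $(2+z)/4$ accordingly. Action $6$ has cost $y$ and reports a bit with mean $(2+x)/4$. Let $Z$ be the vertex set of the subdivision of $K$ by the planes $x=0$, $z=0$, and $z=y$. The costs are affine on each piece, so the lemma applies. For actions $5$ and $6$, the squared Hellinger distance and the Kullback--Leibler divergence are both comparable to the squared distance in the coordinates observed.

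\emph{Upper bound.} Suppose that $\varphi(\gamma)>0$, and take a maximizer in~\eqref{eq:philin}. By action $5$, the coordinates $y$ and $z$ vary by at most $C\gamma^{-1/2}$ among its points. By actions $4$ and $3$, some point has $z<0$ and some point has $y<z$. Hence $y\le C\gamma^{-1/2}$ at all points. By action $6$, the coordinate $x$ then varies by at most $C\gamma^{-3/4}$, and by actions $1$ and $2$ it takes both signs. So $\varphi(\gamma)\le C\gamma^{-3/4}$. Now apply Theorem~\ref{thm:upper} with $\gamma=(n/\ln^2n)^{4/7}$.

\emph{Lower bound.} For small constants $c_1,c_2>0$, put
\[
\Gamma=c_2\,n^{4/7}(\ln n)^{1/7},\qquad y_0=c_1\sqrt{(\ln n)/\Gamma},\qquad \eps=c_1\sqrt{y_0/\Gamma}.
\]
Then $\Gamma/y_0=O(n^{6/7})$ and $\Gamma/\eps=c_2^{7/4}c_1^{-3/2}\,n$. Suppose that some forecaster guarantees $n\E R_n\le\kappa\Gamma$. Let $T_i$ be the number of times it plays action $i$. Let $P_+$, $P_-$, and $P_*$ be the laws of its observations under the environments of Section~\ref{sec:lower} for the points
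\[
(\eps,y_0,-y_0),\qquad(-\eps,y_0,-y_0),\qquad(\eps,y_0,2y_0).
\]
By~\eqref{eq:env}, $\sum_if_i\,\E T_i\le\Gamma$ at each of these points. In particular,
\[
\E_+T_1\le\frac\Gamma\eps,\qquad \E_-T_2\le\frac\Gamma\eps,\qquad \E_*T_3\le\frac\Gamma{y_0},\qquad \E_+(T_4+T_5+T_6)\le\frac\Gamma{y_0},\qquad \E_+T_5\le\Gamma .
\]
By the chain rule,
\[
\KL(P_+,P_-)\le C\eps^2\,\E_+T_6\le Cc_1^2,\qquad
\KL(P_+,P_*)\le Cy_0^2\,\E_+T_5\le Cc_1^2\ln n .
\]
We now use Markov's inequality, Pinsker's inequality, and the standard bound $P(A)\ln(1/Q(A))\le\KL(P,Q)+\ln2$. For large $n$ we have $P_*(T_3\ge n/4)\le n^{-1/8}$, and therefore
\begin{align*}
P_+(T_1\ge n/4)&\le\frac{4\Gamma}{\eps n}, &
P_+(T_2\ge n/4)&\le\frac{4\Gamma}{\eps n}+Cc_1,\\
P_+(T_3\ge n/4)&\le Cc_1^2+\frac{8\ln2}{\ln n}, &
P_+(T_4+T_5+T_6\ge n/4)&\le\frac{4\Gamma}{y_0n}.
\end{align*}
Choose $c_1$ small, then $c_2$ small, and then $n$ large. All four probabilities are then less than $1/4$. This contradicts $\sum_iT_i=n$.
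\end{proof}

We do not determine the exact power of the logarithm for each game, and the one in Theorem~\ref{thm:main} is not always the best. For example, no logarithm is needed when $\beta=1/3$, by~\cite{KP17}.

\appendix

\section{Proof of Lemma~\ref{lem:cells}}\label{app:A}

For each nonempty set $J$ of outcomes, let $\cF_J$ be the convex hull of the $H(\cdot,j)$, $j\in J$. Describe all these polytopes by finitely many affine equations and inequalities. Partition $\cF$ into classes according to the signs ($+$, $0$, or $-$) of the affine functions involved. The closure of a class is a polytope, which we call a \emph{block}. If a class meets $\cF_J$, then its block is contained in $\cF_J$.

Fix $\bp$ and a point $\Delta$ of some class. By linear programming duality, there is an affine function $\ell$ with $\ell(H(\cdot,j))\le r(\bp,j)$ for all $j$ and $\ell(\Delta)=\rho(\bp,\Delta)$. Let $J$ be the set of outcomes for which equality holds. Then $\ell\le\rho(\bp,\cdot)$ on $\cF$, with equality on $\cF_J$. By complementary slackness, $\Delta\in\cF_J$. Hence $\rho(\bp,\cdot)$ coincides with $\ell$ on the block of $\Delta$. This shows that $\rho(\bp,\cdot)$ is affine on every block and is a maximum of finitely many affine functions.

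For each vertex $v$ of a block, $\rho(\cdot,v)$ is a minimum of finitely many linear functions. Subdivide the simplex of mixed actions into polytopes on which all the $\rho(\cdot,v)$ are affine, and let $\Pi$ be the set of their vertices. For any $\Delta\in\cF$, the function $\rho(\cdot,\Delta)$ is a convex combination of the $\rho(\cdot,v)$, so it is affine on these polytopes as well. This gives (iii) and (i). Finally, subdivide each block according to which affine piece of $\rho^*$ is largest. The resulting cells satisfy (ii). \qed

\section{Proof of Proposition~\ref{prop:B}}\label{app:B}

Let $W$ be admissible and $u=\max W$. The values $u=1-2^{-k}$, $1$, $9/8$, and $3/2$ correspond to $\beta=(2^k-1)/(2^{k+1}-1)$, $1/2$, $9/17$, and $3/5$.

\emph{Rationality.} The elements of $W$ solve the rational linear system $t_0=0$, $t_w=(1+t_{a(w)}+t_{b(w)})/2$. For a solution of the homogeneous system, if $|t_w|$ is maximal at some $w\ne0$, then it is also maximal at $b(w)$, and eventually at $0$. So the homogeneous system has only the zero solution, and $W$ consists of rationals.

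\emph{Small values.} Nonzero elements of $W$ are at least $1/2$. If $0<w<1$, this forces $b(w)=0$ and $a(w)=2w-1<w$. By induction, all elements of $W$ below $1$ are of the form $1-2^{-k}$.

Suppose that $u>1$. Then $b(u)\ne0$, since otherwise $a(u)=2u-1>u$. So $b(u)\ge1/2$. Also $a(u)>1/2$, which implies $a(u)\ge3/4$. Hence $u\ge9/8$. Conversely, the sets $\{1-2^{-l}:0\le l\le k\}$, $\{0,1\}$, and $\{0,1/2,3/4,9/8\}$ are admissible.

\emph{Large values.} Define a map $T$ of $[1,3/2]$ into itself by $T(w)=2w-1$ for $w\le5/4$ and $T(w)=2w-3/2$ otherwise. Then $w=(1+T(w)+b)/2$ with $b\in\{0,1/2\}$. The orbit of a rational $w$ under $T$ is finite, and together with $0$ and $1/2$ it forms an admissible set. Any rational $u\ge3/2$ can be written as $w+k/2$ with $w\in[1,3/2]$ and $k\ge1$. Adjoin $w+1/2,\ldots,w+k/2$ to the set just built. Since $t+1/2=(1+t+t)/2$, the result is admissible, and its largest element is $u$.

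\emph{Intermediate values.} Let $u<3/2$. We may discard the elements of $W$ that cannot be reached from $u$ by the maps $a$ and $b$. Each $b(w)$ is at most $u-1/2<1$, so it lies in the finite list of numbers $1-2^{-k}\le u-1/2$. Let $q$ be a common denominator of $u$ and of these numbers. Since $a(w)=2w-1-b(w)$, all elements of $W$ are multiples of $1/q$ in $[0,u]$. This leaves finitely many sets to examine. \qed

\end{document}
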